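# Inversion of adjunction for Hodge modules and the ACC for minimal exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimal exponents of hypersurface singularities in a fixed dimension satisfy the ascending chain condition (ACC), answering a question of Mustață and Popa. Their nonzero accumulation points are exactly the minimal exponents in one dimension less. The same holds for the $k$-th spectral number of isolated singularities, for each $k$. The ACC extends to local complete intersections, for which the $m$-Du Bois property is therefore decided by a jet whose order depends only on the dimension. The main tool is an inversion of adjunction theorem for arbitrary mixed Hodge modules.

## 1. Introduction

We work over $\mathbb C$. Let $f\neq0$ be a regular function on a smooth variety, vanishing at $x$. Saito's *minimal exponent* $\tilde\alpha_x(f)$ is the negative of the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the local Bernstein–Sato polynomial. It is $\infty$ at smooth points of $\{f=0\}$, and $\min(\tilde\alpha_x(f),1)$ is the log canonical threshold.

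Chen, Dirks, Mustață and Olano [CDMO] extended the definition to local complete intersections (lci) $Z$ of codimension $r$ in a smooth variety. The number
$$a_x(Z)=\tilde\alpha_x(Z)-r$$
depends only on $(Z,x)$. It governs higher singularities: $Z$ is $m$-Du Bois at $x$ if and only if $a_x(Z)\ge m$, and $m$-rational at $x$ if and only if $a_x(Z)>m$ [MP2, CDMO, CDM].

### What was known

The basic structural theorems about log canonical thresholds are semicontinuity, inversion of adjunction and the ACC.

The first two have higher analogues. Mustață and Popa [MP1] proved semicontinuity and a restriction inequality for minimal exponents, and Chen [Ch] proved inversion of adjunction. Beyond the lci case, Kawakami and Witaszek [KW] proved inversion of adjunction for $m$-rational singularities, and Ning [Ni] proved that strict $m$-Du Bois singularities deform.

The ACC for log canonical thresholds, conjectured by Shokurov, was proved on smooth varieties by de Fernex, Ein and Mustață [dFEM], and in general by Hacon, McKernan and Xu [HMX]. The accumulation points in the smooth case were determined by de Fernex–Mustață [dFM] and Kollár [Ko].

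Mustață and Popa asked whether minimal exponents satisfy the ACC [MP1, §6]. The results above settle this only for exponents at most $1$. They say nothing about exponents greater than $1$, which is the range of higher singularities. To my knowledge the question has remained open.

### Results

Let $\mathcal T_n$ be the set of finite minimal exponents $\tilde\alpha_x(f)$ on smooth $n$-dimensional varieties. In particular $\mathcal T_0=\emptyset$.

**Theorem A.** *For every $n\ge1$, the set $\mathcal T_n$ contains no infinite strictly increasing sequence. Its set of accumulation points is $\mathcal T_{n-1}\cup\{0\}$.*

The hypersurfaces need not be reduced or have isolated singularities.

**Corollary B.** *Fix $n$.*

1. *The numbers $a_x(Z)$, for singular points of $n$-dimensional lci varieties of any embedding dimension, satisfy the ACC.*
2. *There is $\varepsilon(n)>0$ such that, for every integer $m\geq0$, an $n$-dimensional lci variety with $a_x(Z)>m-\varepsilon(n)$ is $m$-Du Bois at $x$.*
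3. *There is $N(n)$ such that, for every $m\geq 0$, whether an $n$-dimensional lci variety $Z$ is $m$-Du Bois at $x$ depends only on the $\mathbb C$-algebra $\mathcal O_{Z,x}/\mathfrak m_x^{N(n)}$.*

An isolated hypersurface singularity in $n$ variables has Steenbrink spectrum $\alpha_1\le\dots\le\alpha_\mu$, normalized to lie in $(0,n)$, and $\alpha_1=\tilde\alpha$.

**Theorem C.** *Fix $n,k\ge1$. The numbers $\alpha_k(f)$, for isolated singularities in $n$ variables with $\mu\ge k$, satisfy the ACC. Their set of accumulation points is $\mathcal T_{n-1}\cup\{0\}$.*

These results rest on an effective perturbation theorem. Let $0\in X$ be a point of a smooth variety, with ideal $\mathfrak m$, and let $0\ne f\in\mathfrak m$. A *log resolution of $(f,\mathfrak m)$* is a projective birational morphism $\pi:Y\to X$ such that $Y$ is smooth, $\pi$ is an isomorphism over $\{f\neq0\}$, the divisor of $\pi^*f$ has simple normal crossing support, and $\mathfrak m\mathcal O_Y$ is invertible. Put
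$$\theta=\max_{\pi(E)=\{0\}}\frac{\operatorname{ord}_E f}{\operatorname{ord}_E\mathfrak m},$$
where $E$ runs over prime divisors of $Y$. Let $\sigma_0(f)\in\mathbb Q\cup\{\infty\}$ be the minimum of $\tilde\alpha_x(f)$ over the zeros $x\ne0$ of $f$ in a sufficiently small neighbourhood of $0$.

**Theorem D.** *If $\operatorname{mult}_0g>\theta$, then $\tilde\alpha_0(f+g)\ge\tilde\alpha_0(f)$. Equality holds if $\tilde\alpha_0(f)<\sigma_0(f)$.*

For log canonical thresholds this is $\mathfrak m$-adic semicontinuity [Ko, dFEM]. For minimal exponents, the known general estimate had an error term $n/\operatorname{mult}_0g$ [MP1]. There are also formulas for the spectrum of $f+h^N$ with $h$ fixed and $N\gg0$ [S5, GLM]. For the ACC it is essential to have no error term and a bound independent of the perturbation.

Theorem D is deduced from the following form of inversion of adjunction. Here $\Psi_z$ denotes nearby cycles along $z=0$, and $V_u$ is the Kashiwara–Malgrange filtration along $u=0$.

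**Theorem E.** *Let $M$ be a mixed Hodge module on a smooth variety with étale coordinates $z,u,\dots$. Let $p\in\mathbb Z$ and $\alpha\in\mathbb Q_{>0}$. If $F_p\Psi_zM\subset V_u^\alpha\Psi_zM$, then $F_pM\subset V_u^\alpha M$ on $U\setminus\{z=0\}$ for some neighbourhood $U$ of $\{z=0\}$.*

### Method

We specialize the Hodge module of the graph of $f$ to a weighted normal cone, in the manner of Verdier [Ve]. With suitable weights, $f$ and $f+g$ have the same specialization, and a topological argument shows that this specialization retains the relevant information about $f$. Inversion of adjunction transfers the information to $f+g$.

The passage from Theorem D to Theorem A follows the generic limit strategy of [dFM, Ko, dFEM]. We add Artin approximation so that Hodge modules are needed only on algebraic varieties. For other results relating Hodge filtrations on localizations to $V$-filtrations, see [MP1, DY].

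## 2. Preliminaries

### Hodge modules

We use algebraic left $\mathcal D$-modules and denote a mixed Hodge module by its filtered $\mathcal D$-module. For a coordinate $z$, the filtration $V_z^\bullet$ is decreasing, discrete and left continuous, and $\partial_zz-\beta$ is nilpotent on $\mathrm{Gr}_z^\beta$. We write $F_pV^\beta=F_p\cap V^\beta$. We use the following facts from [S1, §§3.1–3.2] and [S2, §2].

**(H1)** Each $F_pM$ is coherent. Morphisms of mixed Hodge modules are strict for $F$.

**(H2)** The module $\Psi_zM=\bigoplus_{0<\beta\le1}\mathrm{Gr}^\beta_zM$, with the induced filtration, is a mixed Hodge module on $\{z=0\}$. Its perverse sheaf is the nearby cycle sheaf. The functor $\Psi_z$ is exact and depends only on $M|_{z\ne0}$.

**(H3)** For $\beta>0$, the map $V_z^\beta M\to V_z^\beta(M[z^{-1}])$ is bijective, and so is $z:F_pV_z^\beta M\to F_pV_z^{\beta+1}M$. Consequently
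$$F_pV_z^\beta M=V_z^\beta(M[z^{-1}])\cap(F_pM)[z^{-1}].$$

**(H4)** The localization $M[z^{-1}]$ is the direct image of $M|_{z\neq0}$, and $M\to M[z^{-1}]$ is a morphism of mixed Hodge modules. On $M[z^{-1}]$ we have $zV_z^\beta=V_z^{\beta+1}$ for all $\beta$, and
$$F_p(M[z^{-1}])=\sum_{i\ge0}\partial_z^i\Big(V^0_z(M[z^{-1}])\cap (F_{p-i}M)[z^{-1}]\Big).$$

### Minimal exponents

Let $\dim X=n$. Let $B_f=\bigoplus_{j\ge0}\mathcal O_X\partial_t^j\delta$ be the direct image of $\mathcal O_X$ under the graph embedding of $f$ in $X\times\mathbb A^1_t$. It is a Hodge module with $F_pB_f=\bigoplus_{j\le p}\mathcal O_X\partial_t^j\delta$, and it has no $t$-torsion.

For a rational number $\gamma=p+\alpha$, with $p\in\mathbb Z_{\ge0}$ and $0<\alpha\le1$, put
$$Q_\gamma(f)=F_pB_f/F_pV_t^\alpha B_f,\qquad \ell_\gamma(f)=\operatorname{length}Q_\gamma(f)_{(0,0)}.$$

**(P1)** The support of $Q_\gamma(f)$ is $\{x: f(x)=0,\ \tilde\alpha_x(f)<\gamma\}\times\{0\}$ ([S4]; see [CDMO, §2]). Thus
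$$\ell_\gamma(f)=0\iff\gamma\le\tilde\alpha_0(f),\qquad \ell_\gamma(f)<\infty\iff\gamma\le\sigma_0(f).$$
In particular $\tilde\alpha_0(f)\le\sigma_0(f)$. All these invariants are étale local.

**(P2)** If $\operatorname{mult}_xf\ge2$, then $\tilde\alpha_x(f)\le n/\operatorname{mult}_xf$ [MP1, Theorem E].

**(P3)** If $f,f'\in\mathfrak m_x^2$ are nonzero and $f-f'\in\mathfrak m_x^e$ with $e\ge2$, then $|\tilde\alpha_x(f)-\tilde\alpha_x(f')|\le n/e$ [MP1, Proposition 6.6].

**(P4)** Suppose that all multiplicities of $\pi^*f$ on a log resolution are at most $C$. Then all local monodromy eigenvalues are $C!$-th roots of unity, so $V^\bullet B_f$ jumps only at points of $\frac1{C!}\mathbb Z$. Hence $Q_\gamma(f)$ is constant for $\gamma$ in each interval $(\frac j{C!},\frac{j+1}{C!}]$, and every finite $\tilde\alpha_x(f)$ lies in $\frac1{C!}\mathbb Z$.

**(P5)** Restricting $f$ to a general fibre of a smooth morphism preserves its minimal exponent at every zero in that fibre [CDMO, Theorem 1.2].

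**(P6)** Minimal exponents add for sums of functions in disjoint sets of variables [S3, Theorem 0.8].

## 3. Inversion of adjunction for Hodge modules

Let $W$ be a smooth affine variety with étale coordinates, one of which is $u$. Let $M$ be a mixed Hodge module on $W$. Fix $p\in\mathbb Z$ and $\alpha\in\mathbb Q_{>0}$.

For $d\geq1$, let $W_d\to W$ be the cyclic cover $y^d=u$. The variety $W_d$ is smooth, with $y$ replacing the coordinate $u$. Pull $M$ back to $\{y\ne0\}$ and take its direct image to $W_d$. The resulting mixed Hodge module is
$$M^{(d)}=\bigoplus_{j\in\mathbb Z/d}y^jM[u^{-1}].$$
The summands are the eigenspaces of the Galois group, and the Hodge filtration respects this decomposition.

The first lemma expresses $F_pV^\alpha_u M$ in terms of a Hodge filtration alone.

**Lemma 3.1.** *Let $d$ be sufficiently large with $d\alpha\in\mathbb Z$, and put $c=d-1-d\alpha$. Then*
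$$F_pM^{(d)}\cap y^cM[u^{-1}]=y^c\,F_pV_u^\alpha M.$$

*Proof.* Write $V^\beta=V_u^\beta(M[u^{-1}])$ and $G_q=(F_qM)[u^{-1}]$. We have
$$y\partial_y(y^jv)=y^j(j+d\,u\partial_u)v.$$
Uniqueness of the $V$-filtration therefore gives $V_y^\beta M^{(d)}=\sum_j y^jV^{1+(\beta-1-j)/d}$, where the $j$-th term depends only on $j$ modulo $d$. Taking $\beta=0$ and $j=d-1-e$, we get from (H4)
$$F_pM^{(d)}=\sum_{i\ge0}\ \sum_{e\bmod d}\partial_y^i\Big(y^{d-1-e}\,(V^{e/d}\cap G_{p-i})\Big).$$
Only $i\le i_0$ contribute, for some $i_0$ independent of $d$.

The terms lying in $y^cM[u^{-1}]$ are those with $e=d\alpha-i$. The term with $i=0$ is $y^c(V^\alpha\cap G_p)$. Since $y^i\partial_y^i$ is a polynomial of degree $i$ in $y\partial_y$, the $i$-th term is contained in $y^c(V^{\alpha-i/d}\cap G_p)$. For large $d$, discreteness and left continuity give $V^{\alpha-i_0/d}=V^\alpha$. We conclude by (H3). ∎

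Now let $z$ be a second coordinate. Put $H=\{z=0\}$ and $\Psi=\Psi_z$. For a mixed Hodge module $P$ on $W$ or on $H$, write
$$Q(P)=F_pP/F_pV_u^\alpha P.$$
This coherent sheaf is supported on $\{u=0\}$.

**Theorem 3.2.** *Assume that $F_p\Psi M$ has no $u$-torsion. There are a coherent sheaf $\mathcal Q$ on $W$, equal to $Q(M)$ on $W\setminus H$, and a finite filtration of $\mathcal Q/z\mathcal Q$ with the following properties.*

1. *The sheaf $\operatorname{gr}(\mathcal Q/z\mathcal Q)$ is a quotient of $Q(\Psi M)$.*
2. *Let $S=\operatorname{Supp}Q(\Psi M)$. Suppose that, for every $d$, the module $\Psi(M^{(d)})$ has no nonzero section supported over $S$. Then $\mathcal Q$ has no $z$-torsion and $\operatorname{gr}(\mathcal Q/z\mathcal Q)\cong Q(\Psi M)$.*

*Proof.* By (H2) we may assume $M=M[z^{-1}]$. Choose $d$ and $c$ so that Lemma 3.1 applies to both $M$ and $\Psi M$. Put
$$N=M^{(d)},\qquad M_\beta=\mathrm{Gr}_z^\beta M,\qquad N_\beta=\mathrm{Gr}^\beta_zN.$$
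Multiplication by $z$ gives isomorphisms $M_\beta\cong M_{\beta+1}$ and $N_\beta\cong N_{\beta+1}$ for all $\beta$. They map $F_p$ into $F_p$, and do so bijectively when $\beta>0$. In particular, $F_pM_\beta$ has no $u$-torsion for any $\beta\in\mathbb Q$.

*Step 1: the localization map $N_\beta\to N_\beta[y^{-1}]$ is surjective.* The operator $\partial_zz$ acts locally finitely on $N/V_z^{>\beta}N$, and its generalized $\beta$-eigenspace is $N_\beta$. Multiplication by $y$ commutes with this operator and is surjective on $N$. It is therefore surjective on the direct summand $N_\beta$ of $N/V_z^{>\beta}N$. This proves the claim.

The cover is étale over $u\ne0$, and there both $F$ and $V_z$ on $N$ are pulled back from $M$. By (H4), it follows that $(\Psi N)[y^{-1}]=(\Psi M)^{(d)}$ as filtered modules. Strictness now gives Galois-equivariant surjections
$$F_pV_z^\beta N\twoheadrightarrow F_pN_\beta\twoheadrightarrow F_p(M_\beta)^{(d)}\qquad(0<\beta\le1).\tag{3.1}$$

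*Step 2: lifting sections.* For $\beta>0$ define coherent $\mathcal O_W$-modules
$$L^\beta=F_pV_z^\beta M,\qquad K^\beta=\{v\in F_pV_u^\alpha M:\ y^cv\in V_z^\beta N\}.$$
By Lemma 3.1, multiplication by $y^c$ identifies $K^\beta$ with the $y^c$-eigenspace of $F_pV^\beta_zN$. Hence (H3) gives
$$L^{\beta+1}=zL^\beta,\qquad K^{\beta+1}=zK^\beta.\tag{3.2}$$

We claim that $K^\beta\subset L^\beta$. A section $v\in K^\beta$ lies in $V_z^\beta M$ on $\{u\neq0\}$, so $u^jv\in V_z^\beta M$ for some $j$. If $v$ had $V_z$-order $\beta'<\beta$, its class would be a nonzero $u$-torsion element of $F_pM_{\beta'}$. This is impossible.

Now take $y^c$-eigenspaces in (3.1) and apply Lemma 3.1 to $\Psi M$. Since $F_pM_\beta$ injects into $M_\beta[u^{-1}]$, we obtain
$$\operatorname{im}(K^\beta\to F_pM_\beta)=F_pV_u^\alpha M_\beta\qquad(0<\beta\le1).\tag{3.3}$$

*Step 3: proof of (1).* Put $L=L^{>0}$, $K=K^{>0}$ and $\mathcal Q=L/K$. Off $H$, the filtration $V_z$ is trivial, so $\mathcal Q=Q(M)$ there.

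Filter $\mathcal Q/z\mathcal Q=L/(K+L^{>1})$ by the images of the $L^\beta$ for $0<\beta\le1$. The graded pieces are
$$F_pM_\beta\big/\operatorname{im}(K\cap L^\beta\to F_pM_\beta).\tag{3.4}$$
Since $K^\beta\subset K\cap L^\beta$, assertion (1) follows from (3.3).

*Step 4: proof of (2).* At a point of $H\setminus S$, equations (3.2) and (3.3) show that $K^\beta\to L^\beta/L^{>\beta}$ is surjective for every $\beta>0$. By discreteness, $L^\beta=K^\beta+zL^\beta$ at such a point. Nakayama's lemma gives $L^\beta=K^\beta$ there.

Let $v\in L^\beta\cap V_u^\alpha M$. By the previous paragraph, the class of $y^cv$ in $N/V_z^\beta N$ is supported over $S$. Every $N_{\beta'}$ is isomorphic to a summand of $\Psi N$, so it has no nonzero section supported over $S$. The class of $y^cv$ is therefore zero. We have shown that
$$K^\beta=L^\beta\cap V_u^\alpha M\qquad(\beta>0).$$

In particular $K\cap L^\beta=K^\beta$. By (3.3) and (3.4), $\operatorname{gr}(\mathcal Q/z\mathcal Q)\cong Q(\Psi M)$. Moreover $K\cap zL=K^{>1}=zK$, so $\mathcal Q$ has no $z$-torsion. ∎

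*Proof of Theorem E.* We may assume that the variety is affine. By (H3), $V_u^\alpha\Psi M$ has no $u$-torsion, so neither does $F_p\Psi M$. Theorem 3.2(1) gives $\mathcal Q/z\mathcal Q=0$. By Nakayama's lemma, $\mathcal Q$ vanishes near $H$. ∎

## 4. High-order perturbations

We prove a stronger form of Theorem D.

**Theorem 4.1.** *Let $f$, $\pi$ and $\theta$ be as in the introduction, and suppose $\operatorname{mult}_0g>\theta$. Then*
$$\ell_\gamma(f+g)=\ell_\gamma(f)\quad\text{for every rational }\gamma\text{ with } 0<\gamma\le\sigma_0(f).$$

Theorem D follows from (P1). For the inequality, take $\gamma\le\tilde\alpha_0(f)$. For the equality, take $\gamma$ slightly larger than $\tilde\alpha_0(f)$.

### The degeneration

Since $\theta\ge\operatorname{mult}_0f$, we have $f+g\ne0$. Shrink $X$ so that it is affine and has étale coordinates $x_1,\dots,x_n$ generating $\mathfrak m$. Write $\theta=a/b$ with positive integers $a,b$, and put
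$$\mathcal X=\{x_i=z^b\xi_i,\ 1\le i\le n\}\subset X\times\mathbb A^n_\xi\times\mathbb A^1_z,\qquad W=\mathcal X\times\mathbb A^1_u.$$
Then $(\xi,z,u)$ are étale coordinates on $W$. The divisor $H=\{z=0\}$ is the affine space $\mathbb A^n_\xi\times\mathbb A^1_u$, and it lies over $0\in X$. Denote its origin by $o$.

Setting $t=z^au$ identifies $W\setminus H$ with $X\times\mathbb A^1_t\times\mathbb G_m$. Pull $B_f$ back to $W\setminus H$, and let $M$ be its direct image on $W$.

Since $b\operatorname{mult}_0g>a$, the function $g/z^a$ lies in $z\mathcal O_{\mathcal X}$. Put
$$u_g=u+g/z^a.$$
Then $(\xi,z,u_g)$ are also étale coordinates on $W$. We will use two observations.

- We have $u_g|_H=u|_H$. Hence the sheaf $Q(\Psi M)$ is the same whether it is computed with $u$ or with $u_g$.
- Off $H$ we have $u_g=z^{-a}(t+g)$. The automorphism $t\mapsto t+g$ carries the graph of $f$ to the graph of $f+g$. Hence, for $\gamma=p+\alpha$, the sheaf $Q(M)|_{W\setminus H}$ computed with $u_g$ is the pullback of $Q_\gamma(f+g)$.

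Let $N_{g,d}$ be the module $M^{(d)}$ formed with respect to $u_g$. It lives on $\mathcal X\times\mathbb A^1_y$, where $y^d=u_g$.

**Lemma 4.2.** *For every $d\ge1$:*

(a) *$\Psi N_{0,d}$ has no nonzero section supported on $\{y=0\}$;*

(b) *$\Psi N_{g,d}$ has no nonzero section supported at the point $\xi=0$, $y=0$.*

*Proof.* In case (a), set $g=0$. Let $\kappa$ be the inclusion of the smooth locally closed subvariety
$$T=\{f+g=z^ay^d,\ zy\ne0\}\subset\mathcal X\times\mathbb A^1_y.$$
On $\{z\ne0\}$, the perverse sheaf of $N_{g,d}$ is a shift of $R\kappa_*\mathbb Q_T$. Nearby cycles commute with Verdier duality up to shift. It therefore suffices to show that $\psi_z(\kappa_!\mathbb Q_T)$ has zero stalk at every point of the closed set in question. Indeed, the exceptional restriction of $\Psi N_{g,d}$ to that set then vanishes, so there is no nonzero submodule supported on it.

Let $Y\to X$ be a log resolution of $(f+g,\mathfrak m)$. In case (a), take the given resolution $\pi$. The proper map
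$$(Y\times_X\mathcal X)\times\mathbb A^1_y\to\mathcal X\times\mathbb A^1_y$$
is an isomorphism over a neighbourhood of $T$. Nearby cycles commute with proper direct image. By proper base change, it suffices to prove the vanishing upstairs at each point
$$P=(\eta,\ \xi^0,\ z=0,\ y=0)$$
of the closure of $T$. Here $\eta\in Y$ lies over $0$, and $\xi^0=0$ in case (b).

Choose analytic coordinates $s_1,\dots,s_n$ at $\eta$ such that
$$f+g=\prod_i s_i^{a_i},\qquad \mathfrak m\mathcal O_Y=\Big(\prod_i s_i^{b_i}\Big).$$
Some $a_i$ is positive. Write $x_j=\epsilon_j\prod_i s_i^{b_i}$, where, say, $\epsilon_1$ is a unit. Put $\tau=\xi_1/\epsilon_1$. On the closure of $T$ we have $\xi_j=\epsilon_j\tau$ for all $j$. Near $P$ we may therefore work in the analytic space
$$Z=\Big\{(s,\tau,z,y):\ z^b\tau=\prod s_i^{b_i},\quad z^ay^d=\prod s_i^{a_i}\Big\}.$$
Here $T=Z\cap\{zy\ne0\}$ and $P=(0,\tau_0,0,0)$. In case (b), $\tau_0=0$.

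*Claim: there is an index $i$ such that $a_i>0$ and either $b_i=0$ or $\tau_0=0$.*

Suppose not. Then $\tau_0\ne0$, so we are in case (a), and $a_i>0$ implies $b_i>0$. The definition of $\theta$ gives $ab_i-ba_i\ge0$ for every $i$. On $T$ we have
$$\tau^a=y^{bd}\prod_i s_i^{\,ab_i-ba_i}.$$
This identity extends to the closure of $T$. Evaluating it at $P$ gives $\tau_0=0$, a contradiction.

Fix an index $i$ as in the claim. For $r\in[0,1]$, consider the map
$$(s_i,\tau,y)\longmapsto(r^ds_i,\ r^{db_i}\tau,\ r^{a_i}y),$$
which leaves the other coordinates unchanged. It preserves $Z$, the function $z$, the locus $\{y=0\}$, and every polydisc $\Delta$ centred at $P$. For $r=0$ its image lies in $\{y=0\}$.

Let $\widetilde Z_\Delta$ be the pullback of $Z\cap\Delta$ to the universal cover of the punctured $z$-disc. The stalk cohomology at $P$ is
$$\varinjlim_\Delta H^\bullet\big(\widetilde Z_\Delta,\ \widetilde Z_\Delta\cap\{y=0\};\mathbb Q\big).$$
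The maps above form a homotopy of pairs from the identity to a map into the subspace $\{y=0\}$. Hence all these relative cohomology groups vanish. ∎

### Proof of Theorem 4.1

Write $\gamma=p+\alpha$ as in Section 2. Shrink $X$ so that $Q_\gamma(f)$ vanishes away from $(0,0)$. Put $\ell=\ell_\gamma(f)<\infty$.

Since $B_f$ has no $t$-torsion, $M$ embeds in $M[u^{-1}]=N_{0,1}$. By Lemma 4.2(a) and exactness of $\Psi$, the module $\Psi M$ has no $u$-torsion. We can therefore apply Theorem 3.2 with either $u$ or $u_g$. Denote the resulting sheaves by $\mathcal Q_0$ and $\mathcal Q_g$.

*The coordinate $u$.* Lemma 4.2(a) verifies the hypothesis of Theorem 3.2(2). So $\mathcal Q_0$ has no $z$-torsion. Off $H$ it is the pullback of $Q_\gamma(f)$, so it is supported on the line $\Lambda=\{\xi=0,\ u=0\}$. It is thus a finite $\mathbb C[z]$-module of rank $\ell$ without $z$-torsion. Hence $\mathcal Q_0/z\mathcal Q_0$ has length $\ell$ and vanishes away from $o$. By Theorem 3.2(2), the same holds for $Q(\Psi M)$.

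*The coordinate $u_g$.* We now know that $S\subset\{o\}$. Lemma 4.2(b) therefore verifies the hypothesis of Theorem 3.2(2). So $\mathcal Q_g$ has no $z$-torsion, and $\mathcal Q_g/z\mathcal Q_g$ has length $\ell$.

Suppose that $\operatorname{Supp}Q_\gamma(f+g)$ had a component $\Sigma$ of dimension $e\ge1$ through the origin. The closure of $\Sigma\times\mathbb G_m$ in $W$ would lie in $\operatorname{Supp}\mathcal Q_g$, have dimension $e+1$, and contain $\Lambda$. It would then meet $H$ in dimension $e$. This contradicts the finite length of $\mathcal Q_g/z\mathcal Q_g$.

The components not passing through the origin give closures disjoint from $H$. So, near $H$, the sheaf $\mathcal Q_g$ is supported on $\Lambda$, has no $z$-torsion, and has rank $\ell_\gamma(f+g)$ over $\mathbb C[z]$. Hence $\ell_\gamma(f+g)=\ell$. ∎

## 5. Approximation by germs with bounded resolutions

Let $\mathcal O^h\subset\mathbb C[[x_1,\dots,x_n]]$ be the henselization of $\mathbb C[x]_{(x)}$, with maximal ideal $\mathfrak m$. A choice of étale coordinates identifies any germ on a smooth $n$-fold with an element of $\mathcal O^h$. Finitely many such elements are defined on a common étale neighbourhood of the origin. Log resolutions pull back to étale neighbourhoods with the same multiplicities.

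**Proposition 5.1.** *Let $(f_i)$ be a sequence of nonzero elements of $\mathfrak m^2$ with bounded multiplicities. After passing to a subsequence, there are an integer $C$ and nonzero germs $f_i'\in\mathfrak m^2$ such that:*

1. *$f_i-f_i'\in\mathfrak m^i$;*
2. *on some étale neighbourhood of $0$, the pair $(f'_i,\mathfrak m)$ has a log resolution on which all multiplicities of $f'_i$ are at most $C$.*

*Proof.* Fix a nonprincipal ultrafilter on $\mathbb N$, and let $\mathbb K$ be the corresponding ultrapower of $\mathbb C$. This is an algebraically closed field. The sequences of coefficients of the $f_i$ define a series $\varphi\in\widehat R=\mathbb K[[x]]$. It is nonzero because the multiplicities are bounded.

By resolution for excellent schemes of characteristic zero [Te], there is a log resolution $Y\subset\mathbb P^q_{\widehat R}$ of $(\varphi,(x))$, with $Y$ regular. Let $J_1,\dots,J_l$ be the ideals of the components of its normal crossing divisor. Write
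$$\varphi\,\mathcal O_Y=\prod J_j^{a_j},\qquad (x)\mathcal O_Y=\prod J_j^{b_j},\tag{5.1}$$
and put $C=\max a_j$. Fix an integer $e>\operatorname{mult}\varphi$.

*Step 1: algebraization.* Let $R$ be the henselization of $\mathbb K[x]_{(x)}$. To an $R$-algebra $A$, assign the set of the following data:

- an element $\varphi'\in A$;
- a finitely presented closed subscheme $Y'\subset\mathbb P^q_A$ such that $Y'\to\operatorname{Spec}A$ is an isomorphism over $\{\varphi'\ne0\}$;
- locally principal ideals $J'_1,\dots,J'_l$ on $Y'$ satisfying the analogue of (5.1).

This functor commutes with filtered colimits. By Artin approximation [Ar, Theorem 1.12], there are such data $(\varphi',Y',J'_j)$ over $R$ that agree with $(\varphi,Y,J_j)$ modulo $(x)^e$. In particular $\varphi'\ne0$.

*Step 2: $Y'$ is a log resolution.* The schemes $Y$ and $Y'$ have the same closed fibre. Since $e\geq2$, they also have the same cotangent spaces at closed points. These spaces have dimension $n$, and the local equations of those $J_j'$ that vanish at a given closed point are linearly independent in its cotangent space.

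Let $Y''\subset Y'$ be the reduced closure of $\{\varphi'\ne0\}$. It is integral, and it is proper and birational over $R$. By the dimension formula, its local ring at each closed point $\eta$ has dimension $n$. Thus $\mathcal O_{Y',\eta}$ has dimension at least $n$ and embedding dimension $n$. It is therefore regular and equal to $\mathcal O_{Y'',\eta}$.

It follows that $Y''$ is an open and closed subscheme of $Y'$. The closed fibre of $Y$ is connected by Zariski's theorem, so $Y'$ is connected. Hence $Y'=Y''$. So $Y'$ is regular, and the $J'_j$ define a simple normal crossing divisor. The multiplicities of $\varphi'$ are the $a_j$.

*Step 3: specialization.* This resolution descends to an étale neighbourhood of the origin in $\mathbb A^n_{\mathbb K}$. Spread out the pointed neighbourhood, the function and the resolution over a finitely generated $\mathbb Q$-subalgebra $A_0\subset\mathbb K$. We may assume that every geometric fibre is a log resolution satisfying (5.1). We may also assume that $A_0$ contains the coefficients of $\varphi$ in degrees less than $e$, and that the congruence $\varphi'\equiv\varphi\bmod (x)^e$ holds over $A_0$.

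Represent a finite set of generators of $A_0$ by sequences of complex numbers. Their finitely many defining relations hold for all $i$ in some member of the ultrafilter. For these $i$ we obtain homomorphisms $A_0\to\mathbb C$. For all $i$ in a possibly smaller member, the $i$-th homomorphism sends the coefficients of $\varphi$ in degrees less than $e$ to those of $f_i$.

Specializing gives, for infinitely many $i$, a germ congruent to $f_i$ modulo $\mathfrak m^e$ and satisfying (2). The constant $C$ does not depend on $e$. Choosing increasing indices as $e\to\infty$ gives the required subsequence. ∎

## 6. Proofs of the main results

**Proposition 6.1.** *In Proposition 5.1, after passing to a further subsequence, we may assume that $\lambda=\tilde\alpha_0(f_i')$ and $\sigma=\sigma_0(f'_i)$ are independent of $i$. Then $\lambda\leq\sigma$, and for $i>C$:*

1. *$\lambda\le\tilde\alpha_0(f_i)\le\lambda+n/i$;*
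2. *if $\lambda<\sigma$, then $\tilde\alpha_0(f_i)=\lambda$;*
3. *$\ell_\gamma(f_i)=\ell_\gamma(f'_i)$ for all rational $0<\gamma\le\sigma$.*

*Moreover, if $\sigma<\infty$, then $\sigma\in\mathcal T_{n-1}$.*

*Proof.* By (P2) and (P4), both invariants of $f'_i$ lie in the finite set
$$\big(\tfrac1{C!}\mathbb Z\cap(0,n/2]\big)\cup\{\infty\}.$$
So we may assume that they are constant. The resolution of $f_i'$ has $\theta\le C$. Assertions (1)–(3) now follow from Theorem D, Theorem 4.1 and (P3).

Suppose $\sigma<\infty$, and fix $i$. By (P1), there is an irreducible curve through $0$ whose general point $x$ satisfies $\tilde\alpha_x(f'_i)=\sigma$. Some coordinate $x_j$ is nonconstant on this curve. By (P5), the restriction of $f'_i$ to a general fibre of $x_j$ has a point with minimal exponent $\sigma$. Hence $\sigma\in\mathcal T_{n-1}$. ∎

### Proof of Theorem A

The set $\mathcal T_n$ is bounded by (P2). Consider a sequence of pairwise distinct numbers $\tilde\alpha_0(f_i)\in\mathcal T_n$ with positive limit. By (P2), the multiplicities of the $f_i$ are bounded. Pass to a subsequence as in Proposition 6.1.

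By part (1) of that proposition, the limit is $\lambda$, and almost all terms are at least $\lambda$. So the sequence cannot be strictly increasing. This proves the ACC.

Since the terms are distinct, part (2) forces $\lambda=\sigma$. Hence $\lambda\in\mathcal T_{n-1}$.

Conversely, if $f$ is a singular germ in $n-1$ variables, (P6) gives $\tilde\alpha_0(f+x_n^j)=\tilde\alpha_0(f)+1/j$ for $j\geq2$. Also $\tilde\alpha_0(x_1^j)=1/j$. So every element of $\mathcal T_{n-1}\cup\{0\}$ is an accumulation point. ∎

### Proof of Corollary B

Let $x$ be a singular point of $Z$. Embed a neighbourhood of $x$ in a smooth variety $X$ of minimal dimension $n+r$. Its ideal is generated by $f_1,\dots,f_r\in\mathfrak m_x^2$. By [CDMO, Theorem 1.2], $\tilde\alpha_x(Z)\le(n+r)/2$, that is,
$$a_x(Z)\le(n-r)/2.\tag{6.1}$$

Put $G=\sum y_jf_j$. By [CDMO, Theorem 1.1], the minimal exponent of $Z$ equals that of $G$ on $X\times(\mathbb A^r\setminus0)$. The sublevel sets of the local minimal exponent of $G$ are closed and invariant under scaling $y$, so their images in $X$ are closed. Hence
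$$a_x(Z)+r=\min_{y\ne0}\tilde\alpha_{(x,y)}(G)\in\mathcal T_{n+2r}.\tag{6.2}$$

**(1)** Along an increasing sequence of values $a_x(Z)$, inequality (6.1) bounds $r$. By (6.2), the sequence lies in a finite union of sets $\mathcal T_{n+2r}-r$. Each of these satisfies the ACC.

**(2)** By (1), for each $m\in\{0,\dots,n\}$ there is an open interval with right endpoint $m$ that contains no value $a_x(Z)$. Take $0<\varepsilon(n)<1$ smaller than the lengths of these intervals. For $m>n$, inequality (6.1) shows that $a_x(Z)>m-\varepsilon(n)$ holds only at smooth points.

**(3)** Take $N\geq2$ with $3n/N<\varepsilon(n)$. Suppose that $Z$ is $m$-Du Bois at $x$, and that $(Z',x')$ is an $n$-dimensional lci germ with
$$\mathcal O_{Z,x}/\mathfrak m_x^N\cong\mathcal O_{Z',x'}/\mathfrak m_{x'}^N.$$
The two germs have the same embedding dimension $n+r$. If $r=0$, both are smooth. Otherwise $r\le n$ by (6.1).

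Choose étale coordinates compatible with the isomorphism. The two ideals $I,I'$ in the henselian local ring of $\mathbb A^{n+r}$ then satisfy $I+\mathfrak m^N=I'+\mathfrak m^N$. Lift a minimal generating set of $(I+\mathfrak m^N)/\mathfrak m^N$ to both $I$ and $I'$. Complete these lifts to minimal generating sets using elements of $I\cap\mathfrak m^N$ and $I'\cap\mathfrak m^N$, respectively. This gives generators $f_j\equiv f'_j\bmod\mathfrak m^N$ for $1\le j\le r$.

By (6.2) and (P3),
$$a_{x'}(Z')\ge a_x(Z)-\frac{n+2r}{N}>m-\varepsilon(n).$$
By (2), $Z'$ is $m$-Du Bois at $x'$. ∎

Part (3) has no analogue for $m$-rational singularities. In $2m+3$ variables, $x_1^2+\dots+x_{2m+2}^2+x_{2m+3}^j$ is $m$-rational for every $j\geq2$, whereas $x_1^2+\dots+x_{2m+2}^2$ is not.

### Proof of Theorem C

By finite determinacy, we may take all isolated singularities to be algebraic. We use two known facts about the spectrum.

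**(Sp1)** If $\beta=p+\alpha$, with $0<\alpha<1$, is a spectral number of $f$, then $F_p\mathrm{Gr}_V^\alpha B_f\ne0$ at the origin. This holds because the spectrum is given by the jumps of the filtration that the microlocal $V$-filtration induces on the Jacobian ring [JKSY, §1]. In particular, $\ell_{\beta+\epsilon}(f)>\ell_\beta(f)$ for small $\epsilon>0$.

**(Sp2)** Suppose that a small deformation of $f$ has several singular points in one fibre. The total number of their spectral numbers in an interval $(c,c+1]$ is at most the corresponding number for $f$ [St]. Summing over intervals, the same holds for $(-\infty,c]$.

**Lemma 6.2.** *Suppose that $f=f'+g$ has an isolated singularity at $0$, where $g\in\mathfrak m^{ke}$ and $e\ge2$. Assume either that $f'\neq0$ and $\sigma:=\sigma_0(f')<\infty$, or that $f'=0$ and $\sigma:=0$. Then $\mu(f)\ge k$ and $\alpha_k(f)\le\sigma+n/e$.*

*Proof.* Choose an injective holomorphic arc $\Gamma$ with $\Gamma(0)=0$. If $f'\neq0$, choose it so that $f'$ vanishes and has minimal exponent $\sigma$ at $\Gamma(s)$ for all small $s\ne0$.

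Write $g$ as a finite sum $\sum_\nu h_\nu\, x^{\nu_1}\cdots x^{\nu_k}$, where each multi-index $\nu_j$ has degree $e$. Put
$$g_s=\sum_\nu h_\nu\prod_{j=1}^k\big(x-\Gamma(js)\big)^{\nu_j}.$$
Then $f'+g_s$ is a deformation of $f$. For small $s\ne0$, the function $g_s$ vanishes to order at least $e$ at the $k$ distinct points $\Gamma(js)$. These points are isolated singularities of the zero fibre of $f'+g_s$. By (P3), or by (P2) if $f'=0$, each has minimal spectral number at most $\sigma+n/e$. Now apply (Sp2). ∎

Consider a sequence of pairwise distinct numbers $\alpha_k(f_i)$ with positive limit. Lemma 6.2 with $f'=0$ shows that the multiplicities of the $f_i$ are bounded. Pass to a subsequence as in Proposition 6.1.

By Proposition 6.1(3), (P4) and (Sp1), for $i>C$ every spectral number of $f_i$ smaller than $\sigma$ lies in the finite set $\frac1{C!}\mathbb Z\cap(0,n)$. Since the $\alpha_k(f_i)$ are distinct, we have $\alpha_k(f_i)\ge\sigma$ for large $i$. In particular $\sigma<\infty$. Lemma 6.2 then gives, for large $i$,
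$$\sigma\le\alpha_k(f_i)\le\sigma+\frac n{\lfloor i/k\rfloor}.$$
So the limit is $\sigma\in\mathcal T_{n-1}$, and the sequence is not strictly increasing. Since spectral numbers lie in $(0,n)$, this proves the ACC and shows that every positive accumulation point lies in $\mathcal T_{n-1}$.

Conversely, let $\lambda=\tilde\alpha_0(f')\in\mathcal T_{n-1}$, where $f'$ depends on $x_1,\dots,x_{n-1}$. Viewed as a function of $n$ variables, $f'$ has $\sigma_0(f')=\lambda$. By Bertini's theorem, there is $g_i\in(x_1,\dots,x_{n-1})^i$ such that $f'+g_i$ has an isolated singularity in $n-1$ variables. For large $i$, Theorem D, (P6) and Lemma 6.2 give
$$\lambda+\frac1i\le\alpha_k(f'+g_i+x_n^i)\le\lambda+\frac n{\lfloor i/k\rfloor}.$$
So $\lambda$ is an accumulation point. Finally, Lemma 6.2 applied to $x_1^i+\dots+x_n^i$ shows that $0$ is an accumulation point. ∎
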